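\documentclass{article}

\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\Prob{\mathbb{P}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\fc{\mathfrak{c}}
\def\SL{\mathrm{SL}}
\def\coker{\operatorname{coker}}
\def\Stab{\operatorname{Stab}}

\title{Random Hankel matrices over a DVR\\ and invertibility of Toeplitz matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A Hankel matrix of size $d$ has only $2d-1$ free entries. Draw them
independently in $\Z_p$, according to any law which is not constant
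modulo $p$. We prove that the cokernel of the matrix, and the valuations
of its last principal minors, have the same limit law as for the Haar
measure. A similar result holds over every complete discrete valuation
ring with finite residue field. We deduce that a Toeplitz, symmetric
Toeplitz or Hankel matrix built from independent copies of a nonconstant
random integer, for instance from random signs, is invertible with
probability $1-O(d^{-c})$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\bigskip

\noindent\hrulefill

\bigskip

Let $R$ be a complete discrete valuation ring (DVR), with uniformizer
$\pi$ and normalized valuation $v_R$. Its residue field is supposed to be
finite, of cardinality $q$ and characteristic $p$. The main example is
$R=\Z_p$. To a sequence $a_1,a_2,\ldots$ in $R$ we attach the Hankel
matrices $M_d=(a_{i+j-1})_{1\leq i,j\leq d}$. Each of them is the top left
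corner of the next one, so that their determinants are the principal minors
which occur as denominators in the LU decomposition. Reversing the order of
the columns turns $M_d$ into a Toeplitz matrix.

Matrices with \emph{independent} entries are by now well understood. For
the Haar measure, Abdel-Ghaffar \cite{abdel} and Evans \cite{evans} treated
the determinant and the elementary divisors, and Caruso \cite{carusoLU} the
denominators of the LU decomposition. Wood \cite{wood} proved that, over
$\Z_p$, the limit law of the cokernel is the same for all laws of the
entries which are not constant modulo $p$. In characteristic zero, the
invertibility of most discrete random matrices goes back to Koml\'os
\cite{komlos}, and to Costello, Tao and Vu \cite{ctv} in the symmetric
case; the existence of a LU decomposition is studied in \cite{ouw}. These
results rest on the presence of about $d^2$ independent variables. For
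Hankel and Toeplitz matrices much less is available. Daykin \cite{daykin}
found the law of the rank over a finite field and Caruso
\cite{carusoEuclid} that of the valuation of a subresultant, both for the
Haar measure. The limiting spectral measures are known \cite{bdj}, and
invertibility has been studied for circulant matrices, whose eigenvalues
are explicit \cite{meckes}. We know of no earlier proof that a Toeplitz
matrix of random signs is invertible with probability tending to $1$.

In \S\ref{sec:stats} we prove the counterpart of Wood's theorem for Hankel
matrices, jointly for consecutive sizes and with a rate of convergence
(Theorems \ref{th:univ} and \ref{th:rate}). In \S\ref{sec:appl} we apply it
to the invertibility of Toeplitz matrices in characteristic zero (Theorem
\ref{th:invert}) and to the denominators of the LU decomposition (Corollary
\ref{cor:LU}).

The proof views the sequence $(a_i)$ as a random walk on a space of
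lattices. Over the real numbers, the analogous walk governs Diophantine
approximation on Cantor sets; see Simmons and Weiss \cite{sw}, Khalil and
L\"uthi \cite{kl}, and B\'enard, He and Zhang \cite{bhz}. We borrow from
\cite{bh,bhz} the plan of showing that the walk has almost full dimension
and concluding by a variance bound, and our Lemma \ref{lem:three} is an
entropic form of their subcritical projection estimates. In those papers,
dimension is gained through Bourgain's projection theorem, which fails over
rings of Laurent series because of their subrings. We use instead the
information that the walk retains about its last step. This is a version at
finite scale of Furstenberg's entropy \cite{furstenberg}, and its link with
dimension is in the spirit of \cite{ly}. Apart from the basic properties of
Shannon entropy \cite{ct}, the proof is self-contained.

\section{Statistics of random Hankel matrices}
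\label{sec:stats}

Call a probability law on $R$ \emph{nondegenerate} if it is not supported
on a coset of a proper closed additive subgroup. For $R=\Z_p$ this means
that it is not supported on a single class modulo $p$, a condition which is
clearly necessary in the following statement.

\begin{theo}
\label{th:univ}
Let $a_1,a_2,\ldots$ be independent, with a common nondegenerate law on
$R$. For all finite $R$-modules $C_0,\ldots,C_\ell$, the limit
$$\lim_{d\to\infty}\Prob\big[\coker M_{d-i}\simeq C_i \text{ for }
0\leq i\leq\ell\big]$$
exists and does not depend on the law of the $a_i$'s. For each $\ell$,
these limits sum to $1$.
\end{theo}

We shall derive this from a quantitative statement modulo $\pi^N$. Fix
$N\geq1$ and set $A=R/\pi^NR$ and $\cA=A[[x]]$. For
$\alpha=\sum_{i\geq1}a_ix^i\in x\cA$, let $M_d(\alpha)$ be the Hankel matrix
of its coefficients and $Z_d(\alpha)$ the isomorphism class of its cokernel
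over $A$, with $Z_0(\alpha)=0$. Given $\eta\in(0,1]$, a random element
$\xi$ of $A$ is \emph{$\eta$-spread} if $|\E[\chi(\xi)]|\leq1-\eta$ for
every nontrivial additive character $\chi$ of $A$.

\begin{theo}
\label{th:rate}
There is a universal constant $C$ with the following property. Let
$\xi_1,\xi_2,\ldots$ be independent $\eta$-spread elements of $A$. Fix
$e_0\in x\cA$ and $e_i\in x^i\cA^\times$ for $i\geq1$, and set
$$\alpha=e_0+\sum_{i\geq1}\xi_ie_i.$$
Let $\alpha^\star$ be uniform on $x\cA$. Then, for all $d\geq1$, the total
variation distance between the laws of
$(Z_i(\alpha))_{d-\sqrt d\leq i\leq d}$ and
$(Z_i(\alpha^\star))_{d-\sqrt d\leq i\leq d}$ is at most
$(|A|/\eta)^C\,d^{-1/6}$.
\end{theo}

The basic case is $e_0=0$, $e_i=x^i$. The general one costs nothing more
and will serve for symmetric Toeplitz matrices.

\begin{cor}
\label{cor:rank}
Under the assumptions of Theorem \ref{th:univ}, for each $j\geq1$, the
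probability that $M_d$ has corank at least $j$ modulo $\pi$ tends to
$q^{1-2j}$.
\end{cor}

Until the end of \S\ref{subsec:law}, we keep the data of Theorem
\ref{th:rate}. \emph{All constants hidden in $O(\cdot)$ are bounded by a
universal power of $|A|/\eta$.} We set $\lambda=\log|A|$ and
$\rho=1-\eta/2$. Thus $N$, $\lambda$ and $(1-\rho)^{-1}$ are $O(1)$. By
Fourier inversion on the residue field, $\xi_i$ lies in any given class
modulo $\pi$ with probability at most $\rho$.

\subsection{Preliminary tools}

This subsection translates the problem into a question about a random
walk, settles the case of the Haar measure, and introduces the entropies
which we will follow along the walk.

\subsubsection{Hankel matrices and lattices}

What follows is a form of the classical link between Hankel matrices and
continued fractions. Set $t=x^{-1}$, $\Gamma=\SL_2(A[t])$ and
$X=\SL_2(A((x)))/\Gamma$, and put
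$$D=\begin{pmatrix}t&0\\0&x\end{pmatrix},\qquad
u(\beta)=\begin{pmatrix}1&\beta\\0&1\end{pmatrix},\qquad\text{so that }
Du(\beta)D^{-1}=u(t^2\beta).$$
For positive integers $i,j,k$ with $j\leq i+k$, let $B(i,j,k)$ be the group
of matrices
\begin{equation}
\label{eq:g}
g=\begin{pmatrix}1+a&b\\c&1+a'\end{pmatrix}\in\SL_2(\cA)
\end{equation}
with $b\in x^i\cA$, $a,a'\in x^j\cA$ and $c\in x^k\cA$. The groups
$G_r=B(r,r,r)$ are normal in $\SL_2(\cA)$. The entries $a,b,c$ are free and
determine $a'$, so $B(i,j,k)$ has index $|A|^{i+j+k-3}$ in $G_1$. We have
$D^{-m}G_rD^m=B(r+2m,r,r-2m)$ for $r>2m$, and
\begin{equation}
\label{eq:conj}
u(\beta)\,g\,u(-\beta)=
\begin{pmatrix}1+a+\beta c&\ b+\beta(a'-a)-\beta^2c\\
c&1+a'-\beta c\end{pmatrix}.
\end{equation}
For a subgroup $B$, we write $B^\beta=u(-\beta)Bu(\beta)$.

The group $G_1$ acts on $x\cA$ on the right by
$\beta\cdot g=(b+\beta(1+a'))/(1+a+\beta c)$. The difference
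$\beta_1\cdot g-\beta_2\cdot g$ is a unit multiple of $\beta_1-\beta_2$.
Hence $g$ permutes the cosets of each $x^r\cA$ and preserves the Haar
measure.

For $y=g\Gamma\in X$, let $Z(y)$ be the isomorphism class of the $A$-module
$gA[t]^2\cap(x\cA)^{\oplus2}$. The function $Z$ is invariant under
$\SL_2(\cA)$.

\begin{lemma}
\label{lem:dict}
For $\beta\in x\cA$, $g\in G_1$, $y\in X$ and $n\geq0$, we have
$$Z(D^nu(\beta)\Gamma)=Z_n(\beta)\qquad\text{and}\qquad
Z(D^nu(\beta)gy)=Z(D^nu(\beta\cdot g)y).$$
\end{lemma}

\begin{proof}
The elements of $D^nu(\beta)A[t]^2$ are the vectors
$(t^n(P+\beta Q),\,x^nQ)$ with $P,Q\in A[t]$. Both coordinates lie in
$x\cA$ exactly when $\deg Q<n$, the coefficients of $x,\ldots,x^n$ in
$\beta Q$ vanish, and $-P$ is the polynomial part of $\beta Q$. The second
condition says that the vector of coefficients of $Q$ is in the kernel of
$M_n(\beta)$. By the Smith normal form, this kernel is isomorphic to the
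cokernel.

For the second formula, note that $h=u(\beta)\,g\,u(-\beta\cdot g)$ is a
lower triangular element of $\SL_2(\cA)$, so that
$D^nhD^{-n}\in\SL_2(\cA)$.
\end{proof}

\subsubsection{Restarting at an invertible minor}

For $\delta\in\cA$, let $w(\delta)$ be the $x$-adic order of $\delta$
modulo $\pi$. If $\beta\in x\cA$, then $w(\beta)$ is the least $i\geq1$
such that $Z_i(\beta)=0$. Indeed, modulo $\pi$, the first row of
$M_i(\beta)$ vanishes for $i<w(\beta)$, while for $i=w(\beta)$ the matrix
is antitriangular with nonzero antidiagonal.

\begin{lemma}
\label{lem:restart}
Let $\gamma\in x\cA$ and $n\geq0$ be such that $Z_n(\gamma)=0$. There
exists $\kappa\in G_1$ with $D^nu(\gamma)\Gamma=\kappa\Gamma$, and
$$Z_{n+i}(\gamma+x^{2n}\beta)=Z_i(\beta\cdot\kappa)\qquad
(\beta\in x\cA,\ i\geq0).$$
The series $\beta$ for which these modules are nonzero for all
$i\in\{1,\ldots,j\}$ are congruent to one another modulo $(\pi,x^{j+1})$.
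\end{lemma}

\begin{proof}
If $n=0$, take $\kappa=u(\gamma)$. Otherwise $M_n(\gamma)$ is invertible,
so we can find $Q$ of degree at most $n$ for which the coefficient of $t^n$
in $Q$ and those of $x,\ldots,x^n$ in $\gamma Q$ take any prescribed
values. Hence $D^nu(\gamma)A[t]^2$ contains the columns of a matrix
$\kappa$ over $\cA$ which is congruent to the identity modulo $x$. Write
$\kappa=D^nu(\gamma)h$, where $h$ has entries in $A[t]$. Then $\det h$ lies
in $A[t]\cap(1+x\cA)=\{1\}$, so $h\in\Gamma$ and $\kappa\in G_1$.

Since $D^{n+i}u(\gamma+x^{2n}\beta)\Gamma=D^iu(\beta)\kappa\Gamma$, the
formula follows from Lemma \ref{lem:dict}. The last condition means
$w(\beta\cdot\kappa)>j$, and the action of $\kappa$ multiplies differences
by units.
\end{proof}

In particular, for $\alpha^\star$ uniform, the process
$(Z_i(\alpha^\star))_i$ starts afresh at each index $n$ where it vanishes,
independently of the first $2n$ coefficients. The gaps between these
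indices are distributed as $w(\alpha^\star)$, which is geometric. Therefore
\begin{equation}
\label{eq:bernoulli}
\text{the events } Z_i(\alpha^\star)=0\ \ (i\geq1)\text{ are independent, of
probability } 1-1/q.
\end{equation}

\begin{lemma}
\label{lem:haar}
For each $k\geq1$ there is a law $\cL_k$ with the following property. If
$\gamma$ is uniform on a coset of $x^{2k+1}\cA$ in $x\cA$ and $n>4k$, the
law of $(Z_{n+i}(\gamma))_{i\geq0}$ is within total variation distance
$2q^{-k}$ of $\cL_k$. The same is then true for $\gamma=\alpha^\star$.
\end{lemma}

\begin{proof}
Let $\cE$ be the event that $Z_i(\gamma)=0$ for some $i\in[k,3k]$. The
largest $n'\leq k$ with $Z_{n'}(\gamma)=0$ depends only on the coset. Apply
Lemma \ref{lem:restart} at the index $n'$, with $j=3k-n'$. It shows that
the failure of $\cE$ prescribes the coefficients of
$x^{2k+1},\ldots,x^{3k}$ in $\gamma$ modulo $\pi$. So
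$\Prob[\cE]\geq1-q^{-k}$.

The process $(Z_i(\gamma))_i$ starts afresh at each index $i\geq k$ where
it vanishes. Let $\sigma$ be the first such index with $\sigma\geq n-k$,
and note that $n-k>3k$. Given $\cE$, the variable $\sigma-(n-k)$ takes the
value $j$ with probability $(1-1/q)q^{-j}$ by \eqref{eq:bernoulli}, and
$(Z_{\sigma+i}(\gamma))_i$ is an independent copy of
$(Z_i(\alpha^\star))_i$. Consequently, given $\cE$ and $\sigma\leq n$, the
law of $(Z_{n+i}(\gamma))_i$ depends only on $k$. We call it $\cL_k$. The
conditioning event has probability at least $1-2q^{-k}$.
\end{proof}

\subsubsection{The random points $Y_n$ and their entropies}

Define
$$\alpha_n=e_0+\sum_{i\leq2n}\xi_ie_i,\qquad Y_n=D^nu(\alpha_n)\Gamma,\qquad
\beta_{n,m}=t^{2n}(\alpha_{n+m}-\alpha_n)\in x\cA.$$
Then $Z_i(\alpha)=Z_i(\alpha_n)$ for $i\leq n$, and
$$Y_{n+m}=D^mu(\beta_{n,m})\,Y_n,\qquad\text{with }\beta_{n,m}
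\text{ independent of }Y_n.$$
The series $t^{2n}e_{2n+i}$ ($1\leq i\leq j$) form a basis of
$x\cA/x^{j+1}\cA$. For $j\leq2m$, the coordinates of $\beta_{n,m}$ in this
basis are $\xi_{2n+1},\ldots,\xi_{2n+j}$. Hence two independent copies
$\beta_1,\beta_2$ of $\beta_{n,m}$ satisfy
\begin{equation}
\label{eq:sep}
\Prob[w(\beta_1-\beta_2)>j]\leq\rho^j\quad(0\leq j\leq2m),\qquad
\E\big[\min(w(\beta_1-\beta_2),2m)\big]=O(1).
\end{equation}

We write $H$ for Shannon entropy and $I$ for mutual information. For an
open subgroup $B$ of $G_1$, let $h_n(B)=H(BY_n)$ be the entropy of the
orbit of $Y_n$ under $B$, and set $h_n(r)=h_n(G_r)$. If $B'\subset B$, each
$B$-orbit is a union of at most $[B:B']$ orbits of $B'$, so
\begin{equation}
\label{eq:lip}
0\leq h_n(B')-h_n(B)\leq\log[B:B'].
\end{equation}
Let $\Stab(y)$ be the stabilizer of $y$ in $G_1$, and let $j_n$ be the
least $j\geq0$ with $Z_{n-j}(\alpha)=0$.

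\begin{lemma}
\label{lem:height}
We have $Y_n=D^{j_n}\kappa\Gamma$ for some $\kappa\in G_1$. The quantities
$\E[j_n]$, $h_n(1)$ and $\E[\log|\Stab(Y_n)|]$ are $O(1)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:restart} to $\alpha_{n-j}$, at the index $n-j$. If
$j_n=j$, it shows that $Y_{n-j}$ is in the $G_1$-orbit of $\Gamma$, whence
the first claim. It also shows that, given $\alpha_{n-j}$, the event
$j_n=j$ prescribes the next $j$ variables $\xi_i$ modulo $\pi$. Thus
$\Prob[j_n=j]\leq\rho^j$, so that $\E[j_n]$ and $H(j_n)$ are $O(1)$.

The $G_1$-orbit of $D^j\kappa\Gamma$ depends only on $j$ and on $\kappa$
modulo $G_{2j+1}$. Hence $h_n(1)\leq H(j_n)+6\lambda\E[j_n]$. If $g\in G_1$
fixes $D^j\kappa\Gamma$, then $\kappa^{-1}D^{-j}gD^j\kappa$ is an element
of $\Gamma$ whose entries have degree at most $2j$. There are at most
$|A|^{8j+4}$ such elements.
\end{proof}

\begin{lemma}
\label{lem:submod}
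If $B_1,B_2\subset B$ are open subgroups of $G_1$, then
$$h_n(B_1)+h_n(B_2)\geq h_n(B_1\cap B_2)+h_n(B)-O(1).$$
\end{lemma}

\begin{proof}
The orbit $BY_n$ is a function of each $B_iY_n$, so the left side is at
least $H(B_1Y_n,B_2Y_n)+h_n(B)$. By Lemma \ref{lem:height}, it is enough to
show that $B_1y\cap B_2y$ consists of at most $|\Stab(y)|$ orbits of
$B_1\cap B_2$. To a point $g_1y=g_2y$ with $g_i\in B_i$, associate
$g_2^{-1}g_1\in\Stab(y)$. If another point $g'_1y=g'_2y$ yields the same
element, then $g'_1g_1^{-1}=g'_2g_2^{-1}$ lies in $B_1\cap B_2$ and sends
the first point to the second.
\end{proof}

Finally, the information retained about the last step is
$$\iota_n(r)=I\big(G_rY_n\,;\,(\xi_{2n-1},\xi_{2n})\big)\geq0.$$

\begin{lemma}
\label{lem:chain}
For $r,m\geq1$, we have
$$I(G_rY_{n+m};\beta_{n,m})\leq\sum_{j=1}^m\iota_{n+j}(r+2m),\qquad
I(G_{r+2m}Y_{n+m};\beta_{n,m})\geq\sum_{j=1}^m\iota_{n+j}(r).$$
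\end{lemma}

\begin{proof}
Knowing $\beta_{n,m}$ amounts to knowing the $m$ pairs
$(\xi_{2i-1},\xi_{2i})$ with $n<i\leq n+m$. Expand each mutual information
by the chain rule, starting from the last pair. The pairs of index greater
than $n+j$ are independent of $\xi_1,\ldots,\xi_{2(n+j)}$. Once they are
fixed, $Y_{n+m}=gY_{n+j}$ for a fixed $g\in D^{m-j}G_1$. The result follows
from the inclusions $G_{r+2m}\subset g^{-1}G_rg$ and
$g^{-1}G_{r+2m}\,g\subset G_r$.
\end{proof}

\subsection{Proof of the main results}

We first show that $h_n(r)$ can hardly decrease with $n$, and that it
increases by about $\iota_n(r)$ at each step. Since $h_n(r)=O(r)$, the
$\iota_n(r)$ must be small on average. We then show that this forces the
entropy to be almost maximal. A variance bound concludes the proof.

\subsubsection{Effect of a block of steps}

Fix $n\geq0$ and $m\geq1$, and write $l=2m$ and $\beta=\beta_{n,m}$. For an
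open subgroup $B$ of $G_{l+1}$, conditioning on $\beta$ gives
\begin{equation}
\label{eq:step}
h_{n+m}(B)=I(BY_{n+m};\beta)+\E\big[h_n\big((D^{-m}BD^m)^\beta\big)\big].
\end{equation}
The groups in the last term point in a direction which depends on $\beta$.
We exploit the fact that independent directions are transverse.

\begin{lemma}
\label{lem:three}
Let $r\geq2l$.

a) We have
$\E[h_n(B(r,r,r-l)^\beta)]\geq\frac23h_n(r)+\frac13h_n(r-l)-O(1)$.

b) If $p\neq2$, we have
$\E[h_n(B(r+l,r,r)^\beta)]\geq\frac23h_n(r)+\frac13h_n(r+l)-O(1)$.
\end{lemma}

\begin{proof}
By Nakayama's lemma, for every $\delta\in\cA$ and $j\geq1$,
\begin{equation}
\label{eq:ann}
|\cA/(\delta,x^j)|\leq|A|^{\min(w(\delta),j)}.
\end{equation}
The left side is also the cardinality of the annihilator of $\delta$ in
$\cA/x^j\cA$. Let $\beta_1,\beta_2,\beta_3$ be independent copies of
$\beta$. Consider the kernels of their Vandermonde matrix and of its
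transpose on $(\cA/x^l\cA)^3$, and let $K$ be the larger of their
cardinalities. Both kernels are killed by $\prod_{i<j}(\beta_i-\beta_j)$.
Thus $\E[\log K]=O(1)$ by \eqref{eq:sep} and \eqref{eq:ann}.

For $r'\geq l$, the map $g\mapsto t^{r'}(a,b,c)$ identifies
$G_{r'}/G_{r'+l}$ with the additive group $(\cA/x^l\cA)^3$. Moreover
$a'\equiv-a$ modulo $x^{r'+l}$ on $G_{r'}$.

a) Take $r'=r-l$. By \eqref{eq:conj}, the group $B_i=B(r,r,r-l)^{\beta_i}$
corresponds to the line spanned by $(-\beta_i,-\beta_i^2,1)$. So $B_1B_2$
is a group, and $G_r$ has index at most $K$ in $B_1\cap B_2$ and in
$B_1B_2\cap B_3$. Lemma \ref{lem:submod} and \eqref{eq:lip} yield
\begin{align*}
h_n(B_1)+h_n(B_2)&\geq h_n(r)+h_n(B_1B_2)-\log K-O(1),\\
h_n(B_1B_2)+h_n(B_3)&\geq h_n(r)+h_n(r-l)-\log K-O(1).
\end{align*}
Add these inequalities and take expectations.

b) Take $r'=r$. The group $B_i=B(r+l,r,r)^{\beta_i}$ is now given by the
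equation $b-2a\beta_i-c\beta_i^2=0$. As $2$ is a unit, $G_{r+l}$ has index
at most $K$ in $B_1\cap B_2\cap B_3$. Two applications of Lemma
\ref{lem:submod} give
$\sum_ih_n(B_i)\geq h_n(r+l)+2h_n(r)-\log K-O(1)$, and we take expectations
again.
\end{proof}

The groups $B(r+l,r,r-l)^\beta$ and $G_r$ are contained in
$B(r,r,r-l)^\beta$, and their intersection is $B(r+l,r,r)^\beta$. Combining
\eqref{eq:step} with Lemmas \ref{lem:submod} and \ref{lem:three}.a), we
obtain, for every $p$ and every $r\geq2l$,
\begin{equation}
\label{eq:key}
h_{n+m}(r)\geq I(G_rY_{n+m};\beta)+\E\big[h_n(B(r+l,r,r)^\beta)\big]
-\frac{h_n(r)-h_n(r-l)}3-O(1).
\end{equation}

\subsubsection{The entropy is almost increasing}

\begin{prop}
\label{prop:mono}
For all $n\geq0$ and $r,\tau\geq1$, we have
$$h_{n+\tau}(r)\geq h_n(r)+\sum_{j=1}^\tau\iota_{n+j}(r)-O(\tau^{2/3}).$$
\end{prop}

\begin{proof}
Fix $m\geq1$ and set $l=2m$. We shall build open subgroups
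$G_{r+l}\supset B_0\supset B_1\supset\cdots\supset B_{l+1}$, with
$\log[B_0:B_1]=O(l)$ and $\log[G_r:B_{l+1}]=O(l^2)$, such that for all $n$
and all $i\in\{1,\ldots,l\}$,
\begin{multline}
\label{eq:heat}
h_{n+m}(B_i)\geq h_n(B_i)+I(B_iY_{n+m};\beta_{n,m})\\
+\theta\,\big(h_n(B_{i+1})-2h_n(B_i)+h_n(B_{i-1})\big)-O(1).
\end{multline}
Here $\theta=\frac13$ if $p\neq2$, and $\theta=\frac12$ if $p=2$.

Admit this for a moment, and let $F_n$ be the mean of the $h_n(B_i)$ for
$1\leq i\leq l$. The second differences in \eqref{eq:heat} telescope. By
\eqref{eq:lip}, their sum is at least $-\log[B_0:B_1]=-O(l)$. Since
$B_i\subset G_{r+l}$, Lemma \ref{lem:chain} then gives
$$F_{n+m}\geq F_n+\sum_{j=1}^m\iota_{n+j}(r)-O(1).$$
Moreover $F_n=h_n(r)+O(m^2)$. When $m$ divides $\tau$, iteration gives the
desired inequality with the error term $O(m^2+\tau/m)$. In general, we use
this with $m=\lceil\tau^{1/3}\rceil$, and then with $m=1$ for the at most
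$\tau^{1/3}$ remaining steps.

\medskip

\emph{Construction for $p\neq2$.} Take $B_i=G_{r+(i+1)l}$. Then
\eqref{eq:heat} follows from \eqref{eq:key} and Lemma \ref{lem:three}.b).

\medskip

\emph{Construction for $p=2$.} Put $L=l(l+1)$ and consider the ideal
$$\fc=x^{r+L}\sum_{j=0}^{N-1}\pi^jx^{L(N-1-j)}\cA.$$
It has $N$ generators and contains $x^{r+NL}$. As $\pi^N=0$, we have
$2\fc\subset\pi\fc\subset x^L\fc$. We also have $\fc^2\subset x^L\fc$. Let
$B_i$ be the group of matrices \eqref{eq:g} with $a,a'\in\fc$ and
$b,c\in x^{il}\fc$. For $i\leq i'\leq l+1$, the map $g\mapsto(b,c)$
identifies $B_i/B_{i'}$ with $(x^{il}\fc/x^{i'l}\fc)^{\oplus2}$. Together
with $B_{l+1}\supset G_{r+(N+1)L}$, this gives the required bounds on
indices.

On $B_0$, the relation $\det g=1$ gives $a'-a=-2a-aa'+bc\in x^L\fc$. It
then follows from \eqref{eq:conj} that $u(\beta)$ normalizes each $B_i$,
and that for $1\leq i\leq l$,
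$$(D^{-m}B_iD^m)^\beta=
\big\{\,g\in B_{i-1}\ :\ b-\beta^2c\in x^{(i+1)l}\fc\,\big\}.$$
Take two independent copies $\beta_1,\beta_2$ of $\beta_{n,m}$ and set
$\delta=\beta_1^2-\beta_2^2$, so that $w(\delta)=2w(\beta_1-\beta_2)$. The
index of $B_{i+1}$ in the intersection of the two corresponding groups is
the cardinality of the annihilator of $\delta$ in $\fc/x^{2l}\fc$. It equals
$|\fc/(\delta,x^{2l})\fc|\leq|\cA/(\delta,x^{2l})|^N$. By \eqref{eq:sep}
and \eqref{eq:ann}, its logarithm has expectation $O(1)$. Lemma
\ref{lem:submod} therefore gives
$$2\,\E\big[h_n\big((D^{-m}B_iD^m)^\beta\big)\big]\geq
h_n(B_{i+1})+h_n(B_{i-1})-O(1).$$
In view of \eqref{eq:step}, this is \eqref{eq:heat}.
\end{proof}

\subsubsection{The entropy is almost maximal}

So far we have only used that the $\xi_i$'s are not concentrated on one
class modulo $\pi$. The full hypothesis enters through a standard
contraction estimate.

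\begin{lemma}
\label{lem:contract}
Let $\xi$ and $\zeta$ be independent random elements of $A^s$. If the
coordinates of $\xi$ are independent and $\eta$-spread, then
$$H(\zeta+\xi)-H(\zeta)\geq\frac\eta{2|A|}\,\big(s\lambda-H(\zeta)\big).$$
\end{lemma}

\begin{proof}
Suppose first that $s=1$. Let $f$ and $f'$ be the laws of $\zeta$ and
$\zeta+\xi$, let $f_0$ be the uniform law, and let $\|\cdot\|$ be the
$\ell^2$ norm. The left side is the mean relative entropy of
$f(\cdot-\xi)$ with respect to $f'$. By Pinsker's inequality and Parseval's
formula, it is at least
$$\tfrac12\,\E\|f(\cdot-\xi)-f'\|^2=\tfrac12\big(\|f\|^2-\|f'\|^2\big)
\geq\tfrac\eta2\,\|f-f_0\|^2.$$
On the other hand, $\log z\leq z-1$ gives
$\lambda-H(\zeta)\leq|A|\cdot\|f-f_0\|^2$.

In general, the chain rule and the independence assumptions give
$H(\zeta+\xi)\geq\sum_iH(\zeta_i+\xi_i\mid\zeta_1,\ldots,\zeta_{i-1})$, and
we apply the case $s=1$ to each term.
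\end{proof}

For $1\leq i\leq S$, the group $B(i,S,S)$ equals $u(x^i\cA)\,G_S$. It is
therefore normalized by $u(x\cA)$. The following quantity measures how far
$Y_n$ is from being uniform in the direction of $u$:
$$\Delta_n(S)=(S-1)\lambda-\big(h_n(S)-h_n(B(1,S,S))\big)\geq0.$$

\begin{lemma}
\label{lem:gain}
We have $\Delta_n(S)=O\big(1+\sum_{j=1}^S\iota_{n+j}(5S)\big)$.
\end{lemma}

\begin{proof}
Let $\beta=\beta_{n,S}$. The group $W=x\cA/x^S\cA\simeq A^{S-1}$ acts
through $u$ on the set of $G_S$-orbits in $X$. The orbits of this action
correspond to the $B(1,S,S)$-orbits in $X$. The stabilizer $W_0$ of $G_Sy$
has at most $|\Stab(y)|$ elements, because each coset $G_Su(\gamma)$ with
$\gamma\in W_0$ meets $\Stab(y)$.

Condition on $B(1,S,S)Y_n$. Then $G_SY_n$ is a random element of a set
which we identify with $W/W_0$. Lift it to $\zeta\in W$, uniformly in its
class. The entropies of $\zeta$ and $\zeta+\beta$ exceed those of $G_SY_n$
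and $G_Su(\beta)Y_n$ by the same amount $\log|W_0|$. Applying Lemma
\ref{lem:contract}, averaging, and using Lemma \ref{lem:height}, we find
$$H(G_Su(\beta)Y_n)-h_n(S)\geq\frac\eta{2|A|}\,\big(\Delta_n(S)-O(1)\big).$$
Since $G_S$ is normal in $G_1$, the left side is
$I(G_Su(\beta)Y_n;\beta)$. Finally $G_Su(\beta)Y_n=G_SD^{-S}Y_{n+S}$ is a
function of $G_{3S}Y_{n+S}$, and Lemma \ref{lem:chain} concludes.
\end{proof}

We now consider the total entropy defect
$$\varepsilon_n(r)=\log[G_1:G_r]-\big(h_n(r)-h_n(1)\big)
=3r\lambda-h_n(r)+O(1).$$
By \eqref{eq:lip}, it is nondecreasing in $r$ and lies between $0$ and
$3r\lambda$.

\begin{prop}
\label{prop:max}
If $n\geq2$ and $1\leq r\leq n^{5/6}$, then
$\varepsilon_n(r)=O(n^{2/3})$.
\end{prop}

\begin{proof}
Set $m=\lceil n^{1/3}\rceil$, $l=2m$, $J=\lceil n^{1/2}\rceil$, $s=Jl$ and
$S=s+l$. It suffices to bound $\varepsilon_n(s)$.

Proposition \ref{prop:mono}, applied between the times $0$ and $n+S$, gives
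$\sum_{j\leq n+S}\iota_j(5S)=O(n^{5/6})$. By Lemma \ref{lem:gain},
\begin{equation}
\label{eq:sumDelta}
\sum_{\nu=0}^{n-1}\Delta_\nu(S)=O(n+S\,n^{5/6})=O(n^{5/3}).
\end{equation}

For $2\leq i\leq J$, write $r=il$ and
$$\Delta_{\nu,i}=l\lambda-\big(h_\nu(B(r+l,S,S))-h_\nu(B(r,S,S))\big).$$
By \eqref{eq:lip}, we have $\sum_i\Delta_{\nu,i}\leq\Delta_\nu(S)$. For
every $\beta\in x\cA$, the subgroups $B(r+l,r,r)^\beta$ and $B(r,S,S)$ of
$G_r$ intersect in $B(r+l,S,S)$. Lemma \ref{lem:submod} thus yields
$$h_\nu(B(r+l,r,r)^\beta)\geq h_\nu(r)+l\lambda-\Delta_{\nu,i}-O(1).$$
We insert this in \eqref{eq:key} and drop the mutual information. In terms
of defects, the result reads
$$\tfrac13\big(\varepsilon_\nu(r)-\varepsilon_\nu(r-l)\big)\leq
\varepsilon_\nu(r)-\varepsilon_{\nu+m}(r)+\Delta_{\nu,i}+O(1).$$
Put $E_\nu=\sum_{i=2}^J\varepsilon_\nu(il)$, which is nonnegative and
$O(Js)$. Summing over $i$ gives
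$$\tfrac13\,\varepsilon_\nu(s)\leq E_\nu-E_{\nu+m}+\Delta_\nu(S)+O(J+l).$$
Now sum over $0\leq\nu<n$. The terms $E_\nu-E_{\nu+m}$ contribute at most
$O(mJs)=O(n^{5/3})$. With \eqref{eq:sumDelta}, we get
$\sum_{\nu<n}\varepsilon_\nu(s)=O(n^{5/3})$. So
$\varepsilon_\nu(s)=O(n^{2/3})$ for some $\nu<n$. Proposition
\ref{prop:mono}, with $\tau=n-\nu$, carries this bound to the time $n$.
\end{proof}

\subsubsection{Estimation of the law of the cokernels}
\label{subsec:law}

We can now prove Theorem \ref{th:rate}. Set $k=\lfloor d^{5/6}/40\rfloor$,
$n=d-10k$ and $s=20k$, so that $s\leq n^{5/6}$. The theorem is trivial for
bounded $d$, so we may assume that $5k\geq\sqrt d$.

Let $F$ be the indicator function of a set of $(5k+1)$-tuples of
isomorphism classes of $A$-modules. Let $P_0$ be its expectation on the
first $5k+1$ terms of a sequence of law $\cL_k$. With
$\beta=\beta_{n,10k}$, define two functions on $X$:
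$$f(y)=F\big((Z(D^iy))_{5k\leq i\leq10k}\big)-P_0,\qquad
\Psi(y)=\E[f(u(\beta)y)].$$
Both are bounded by $1$. Both are invariant under $G_s$, because
$D^iG_sD^{-i}\subset\SL_2(\cA)$ for $0\leq i\leq10k$. By Lemma
\ref{lem:dict},
$$\E\big[F\big((Z_i(\alpha))_{d-5k\leq i\leq d}\big)\big]-P_0
=\E[\Psi(Y_n)].$$
If $\alpha$ is replaced by $\alpha^\star$, the left side is at most
$2q^{-k}$ in absolute value, by Lemma \ref{lem:haar}. It remains to show
that $\E[\Psi(Y_n)]=O(d^{-1/6})$.

\begin{lemma}
\label{lem:var}
Let $y=D^j\kappa\Gamma$ with $\kappa\in G_1$ and $0\leq j\leq k/2$. If $g$
is uniform on $G_1$, then $\E[\Psi(gy)^2]\leq4\exp(-\frac{\eta k}{4N})$.
\end{lemma}

\begin{proof}
For $\gamma\in x\cA$, set $\psi(\gamma)=f(u(\gamma)y)$. Lemma
\ref{lem:dict} gives
$Z(D^iu(\gamma)y)=Z_{i+j}((x^{2j}\gamma)\cdot\kappa)$. By Lemma
\ref{lem:haar}, the mean of $\psi$ on any coset of $x^{2(k-j)+1}\cA$ is
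therefore at most $2q^{-k}$ in absolute value.

By Lemma \ref{lem:dict} again,
$$\E[\Psi(gy)^2]=\E[\psi(\beta_1\cdot g)\,\psi(\beta_2\cdot g)],$$
where $\beta_1,\beta_2$ are independent copies of $\beta$. Let
$\delta=\beta_2-\beta_1$. By \eqref{eq:sep}, the probability that
$w(\delta)>\frac k{2N}$ is at most $2\rho^{k/(2N)}$. Fix $\beta_1,\beta_2$
outside this event. As $x^{w(\delta)}\in(\delta,\pi)$ and $\pi^N=0$, we
have $x^{Nw(\delta)}\in\delta\cA$. Hence
$x^{2(k-j)+1}\cA\subset x\delta^2\cA$.

Let $c$ be uniform on $x\cA$ and independent of $g$, and set
$g_c=u(-\beta_1)\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)
u(\beta_1)\in G_1$. Then
$$\beta_1\cdot g_c=\beta_1,\qquad
\beta_2\cdot g_c=\beta_2-\delta^2\,\frac c{1+c\delta}.$$
The map $c\mapsto c/(1+c\delta)$ is the action of an element of $G_1$, so
$\beta_2\cdot g_c$ is uniform on $\beta_2+x\delta^2\cA$. Replace $g$ by
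$g_cg$, which has the same law, and average over $c$ first. The factor
$\psi(\beta_1\cdot g)$ is unchanged. The other factor becomes the mean of
$\psi$ on a union of cosets of $x^{2(k-j)+1}\cA$. Altogether,
$\E[\Psi(gy)^2]\leq2q^{-k}+2\rho^{k/(2N)}\leq4\rho^{k/(2N)}$.
\end{proof}

Let $\cE$ be the event that $j_n\leq k/2$ and $|\Psi(Y_n)|>1/k$, and put
$\vartheta=4k^2\exp(-\frac{\eta k}{4N})$. Given $G_1Y_n$, the orbit $G_sY_n$
takes at most $[G_1:G_s]$ values. If moreover $\cE$ holds, it takes at most
$\vartheta\,[G_1:G_s]$ values, by Lemma \ref{lem:var} and Markov's
inequality. Conditioning on the indicator of $\cE$, we obtain
$$h_n(s)-h_n(1)\leq\log2+\log[G_1:G_s]+\Prob[\cE]\log\vartheta.$$
Together with Proposition \ref{prop:max}, this gives
$$\frac{\eta k}{4N}\cdot\Prob[\cE]\leq\varepsilon_n(s)+\log(8k^2)
=O(d^{2/3}),$$
so that $\Prob[\cE]=O(d^{-1/6})$. Since $\E[j_n]=O(1)$, we conclude that
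$$|\E[\Psi(Y_n)]|\leq\frac1k+\Prob[\cE]+\Prob[j_n>k/2]=O(d^{-1/6}).$$
Theorem \ref{th:rate} is proved.

\subsubsection{Passing to the limit}

We turn to Theorem \ref{th:univ}. Choose $N$ such that $\pi^{N-1}$ kills
all the $C_i$'s. The cokernel of a matrix over $R$ is then isomorphic to
$C_i$ if and only if the cokernel over $A=R/\pi^NR$ is. No nontrivial
character of $A$ is almost surely constant for a nondegenerate law, so the
images of the $a_i$'s in $A$ are $\eta$-spread for some $\eta>0$. By
Theorem \ref{th:rate}, we may thus assume that their law is the Haar
measure.

In that case, Lemma \ref{lem:haar} shows that the probabilities attached
to two sizes $d,d'>4k+\ell$ differ by at most $4q^{-k}$. Hence they
converge. The bound of that lemma does not depend on $N$. So, for $d>4k$,
the probability that $\pi^{N-1}$ does not kill $\coker M_d$ exceeds the
same probability for $M_{4k+1}$ by at most $4q^{-k}$. The latter tends to
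$0$ as $N\to\infty$, because $\det M_{4k+1}$ is a nonzero polynomial in the
$a_i$'s. In the same way, $\coker M_d$ is generated by $4k+1$ elements with
probability at least $1-4q^{-k}$. The laws of the cokernels are therefore
tight, and the limits sum to $1$.

Corollary \ref{cor:rank} follows from the case $N=1$ of Theorem
\ref{th:rate} and from Daykin's count \cite{daykin}: for $r<d$, exactly
$q^{2r}$ of the $q^{2d-1}$ Hankel matrices of size $d$ over $\F_q$ have
rank at most $r$.

\section{Applications: invertibility and LU decomposition}
\label{sec:appl}

The constant in Theorem \ref{th:rate} is polynomial in $|A|/\eta$. This
allows the prime $p$ to grow with $d$, and so gives information in
characteristic zero. After this application, we return to the
denominators of the LU decomposition over $R$.

\subsection{Invertibility of Toeplitz matrices}

\begin{theo}
\label{th:invert}
There is a universal constant $c>0$ with the following property. Let $\mu$
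be a probability law on $\C$ which is not a Dirac mass, and whose atoms lie
in a finitely generated subring of $\C$. Let $(a_i)_{i\in\Z}$ be
independent with law $\mu$. Then each of the $d\times d$ matrices
$$(a_{i+j-1})_{i,j},\qquad(a_{i-j})_{i,j},\qquad(a_{|i-j|})_{i,j}$$
is singular with probability at most $C_\mu\,d^{-c}$, where $C_\mu$ depends
only on $\mu$.
\end{theo}

The condition on atoms holds for every law on $\Z$, and for every law with
finitely many atoms.

\begin{proof}
A nonzero polynomial in independent atomless variables is almost surely
nonzero. So, if we replace the atomless part of $\mu$ by the uniform
measure of the same mass on $\{0,1\}$, the probability of being singular
can only increase. We may thus assume that $\mu$ is carried by a finitely
generated ring $\Lambda$, and that it has two distinct atoms $z_0,z_1$ of
mass at least $\epsilon>0$. We enlarge $\Lambda$ so that $z_0-z_1$ is a
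unit.

By the Nullstellensatz, $\Lambda$ admits a homomorphism to a number field.
It therefore admits one to $\F_p$ for every large prime $p$ which splits
completely in that field. By Chebotarev's theorem, $[T,2T]$ contains such a
prime for all large $T$. The images of $z_0$ and $z_1$ in $\F_p$ are
distinct, and the sum of two distinct $p$-th roots of unity has modulus at
most $2-p^{-2}$. Hence the images of the $a_i$'s are
$\epsilon p^{-2}$-spread.

\medskip

\emph{Hankel and Toeplitz matrices.} These two cases differ by a reversal
of the columns and a shift of the indices. A singular matrix remains
singular over $\F_p$. By Theorem \ref{th:rate} and \eqref{eq:bernoulli},
this has probability at most
\begin{equation}
\label{eq:final}
\frac1p+\Big(\frac{p^3}\epsilon\Big)^Cd^{-1/6}.
\end{equation}
We take $T=d^c$ with $c=1/(18C+6)$.

\medskip

\emph{Symmetric Toeplitz matrices.} We work over $\F_p$, with $p$ as above
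and odd, and use the classical splitting of such a matrix into two blocks.
Let $\phi$ be the linear form on $\F_p[z,z^{-1}]$ with
$\phi(z^i)=a_{|i|}$. Our matrix represents the symmetric bilinear form
$(f,g)\mapsto\phi(f(z)g(1/z))$ on polynomials of degree less than $d$. This
form is preserved by the involution $f\mapsto z^{d-1}f(1/z)$, whose two
eigenspaces are thus orthogonal.

Put $y=z+1/z$. If $d=2k+1$, the eigenspaces consist of the $z^kP(y)$ with
$\deg P\leq k$, and of the $z^k(z-1/z)P(y)$ with $\deg P<k$. If $d=2k$,
they consist of the $z^{k-1}(z\pm1)P(y)$ with $\deg P<k$. On each of them,
the form becomes $(P,Q)\mapsto\phi(\omega PQ)$, where $\omega$ is one of
$1$, $4-y^2$ and $2\pm y$. In the basis of powers of $y$, it is given by
the Hankel matrix, of size $k$ or $k+1$, of the sequence
$b_i=\phi(\omega y^{i-1})$.

Let $e=\deg\omega$. Then $b_i$ is a fixed linear combination of
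$a_0,\ldots,a_{i-1+e}$, whose last coefficient is $1$ or $\pm2$. Once
$a_0,\ldots,a_{e-1}$ are fixed, the series $\sum b_ix^i$ thus has the shape
required in Theorem \ref{th:rate}, with $\xi_i=a_{i-1+e}$. Each block
therefore obeys the bound \eqref{eq:final}, with $k$ in place of $d$.
\end{proof}

\subsection{Denominators in the LU decomposition}

Suppose that $M_d$ is invertible over the fraction field of $R$ and factors
as $LU$, with $L$ unit lower triangular and $U$ upper triangular. The
entries of the $j$-th column of $L$ are then minors of $M_d$ divided by
$\det M_j$. As in \cite{carusoLU}, the integer $W_j=v_R(\det M_j)$ thus
controls this column in two ways. Its entries lie in $\pi^{-W_j}R$, and
they are determined modulo $\pi^{N-2W_j}$ by the entries of $M_d$ modulo
$\pi^N$, provided that $N>W_j$. The frequencies of the $W_j$'s turn out to
be the same for all nondegenerate inputs.

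\begin{cor}
\label{cor:LU}
There is a probability law $(p_v)_{v\geq0}$, depending only on $R$ and
satisfying $p_0=1-1/q$, such that under the assumptions of Theorem
\ref{th:univ} and for every $v$,
$$\Prob[W_d=v]\to p_v\qquad\text{and}\qquad
\frac1d\,\big|\{j\leq d:W_j=v\}\big|\to p_v\ \text{ in probability}.$$
\end{cor}

\begin{proof}
Since $W_j$ is the length of $\coker M_j$, the first limit comes from
Theorem \ref{th:univ}, and the value of $p_0$ from \eqref{eq:bernoulli}.

For the second one, take $N=v+1$, so that the event $W_j=v$ depends only
on $Z_j$. Let $f_{n,\ell}$ be the proportion of indices $j\in[n,n+\ell)$
with $W_j=v$. For the Haar measure, the process $(Z_j)$ is a concatenation
of independent identically distributed blocks of geometric length. By the
law of large numbers, $f_{n,\ell}$ converges almost surely to a constant
when $n$ is fixed and $\ell\to\infty$. Taking expectations shows that this
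constant is $p_v$. Lemma \ref{lem:haar} then gives
$$\lim_{\ell\to\infty}\ \limsup_{n\to\infty}\ \E|f_{n,\ell}-p_v|=0.$$
By Theorem \ref{th:rate}, this remains true for every nondegenerate law. It
now suffices to cut $\{1,\ldots,d\}$ into intervals of length $\ell$.
\end{proof}

\begin{rem}
The rates obtained here are probably far from optimal. In particular, the
bound of Theorem \ref{th:invert} is not summable in $d$, so it does not
show that all principal minors are simultaneously nonzero with positive
probability. Likewise, Corollary \ref{cor:LU} describes the typical $W_j$,
but gives no upper bound on the largest one.
\end{rem}

\begin{thebibliography}{99}

\bibitem{abdel}
K.~Abdel-Ghaffar, \emph{The determinant of random power series matrices
over finite fields}, Linear Algebra Appl. \textbf{315} (2000).

\bibitem{bh}
T.~B\'enard, W.~He, \emph{Multislicing and effective equidistribution for
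random walks on some homogeneous spaces}, preprint (2024).

\bibitem{bhz}
T.~B\'enard, W.~He, H.~Zhang, \emph{Khintchine dichotomy for self-similar
measures}, preprint (2024).

\bibitem{bdj}
W.~Bryc, A.~Dembo, T.~Jiang, \emph{Spectral measure of large random Hankel,
Markov and Toeplitz matrices}, Ann. Probab. \textbf{34} (2006).

\bibitem{carusoLU}
X.~Caruso, \emph{Random matrices over a DVR and LU factorization},
J. Symbolic Comput. \textbf{71} (2015).

\bibitem{carusoEuclid}
X.~Caruso, \emph{Numerical stability of Euclidean algorithm over
ultrametric fields}, J. Th\'eor. Nombres Bordeaux \textbf{29} (2017).

\bibitem{ctv}
K.~Costello, T.~Tao, V.~Vu, \emph{Random symmetric matrices are almost
surely nonsingular}, Duke Math. J. \textbf{135} (2006).

\bibitem{ct}
T.~Cover, J.~Thomas, \emph{Elements of information theory}, second edition,
Wiley (2006).

\bibitem{daykin}
D.~Daykin, \emph{Distribution of bordered persymmetric matrices in a finite
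field}, J. Reine Angew. Math. \textbf{203} (1960).

\bibitem{evans}
S.~Evans, \emph{Elementary divisors and determinants of random matrices
over a local field}, Stochastic Process. Appl. \textbf{102} (2002).

\bibitem{furstenberg}
H.~Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math.
Soc. \textbf{108} (1963).

\bibitem{kl}
O.~Khalil, M.~L\"uthi, \emph{Random walks, spectral gaps, and Khintchine's
theorem on fractals}, Invent. Math. \textbf{232} (2023).

\bibitem{komlos}
J.~Koml\'os, \emph{On the determinant of $(0,1)$ matrices}, Studia Sci.
Math. Hungar. \textbf{2} (1967).

\bibitem{ly}
F.~Ledrappier, L.-S.~Young, \emph{The metric entropy of diffeomorphisms,
I and II}, Ann. of Math. \textbf{122} (1985).

\bibitem{meckes}
M.~Meckes, \emph{Some results on random circulant matrices}, in High
dimensional probability V, IMS Collections \textbf{5} (2009).

\bibitem{ouw}
S.~Orellana Mateo, J.~Urschel, N.~West, \emph{LU factorization of discrete
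random matrices}, arXiv:2608.08998 (2026).

\bibitem{sw}
D.~Simmons, B.~Weiss, \emph{Random walks on homogeneous spaces and
Diophantine approximation on fractals}, Invent. Math. \textbf{216} (2019).

\bibitem{wood}
M.~M.~Wood, \emph{Random integral matrices and the Cohen--Lenstra
heuristics}, Amer. J. Math. \textbf{141} (2019).

\end{thebibliography}

\end{document}
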